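\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\grad}{grad}
\newcommand{\Proof}{\noindent{\bf Proof: }}

\title{Projectively equivalent Riemannian metrics:\\ arbitrary bifurcations and the global description}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Keywords:} {\small Projectively Equivalent Metrics, Geodesic Rigidity, Levi-Civita Coordinates, Spherical Space Forms}

\vspace{2ex}

\noindent{\bf MSC2020:} {\small 53A20, 53B10, 53C24, 37J35}

\begin{abstract}
Matveev described Riemannian metrics with the same unparameterized geodesics near the points where their relative eigenvalues bifurcate, provided that these eigenvalues are simple somewhere. We give a normal form at every point without this hypothesis. We then describe such pairs globally when one of the metrics is complete.

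As a consequence, a closed manifold carries two nonproportional metrics with the same geodesics if and only if it has a local product structure or is diffeomorphic to a spherical space form with reducible group. This proves Matveev's geodesic rigidity conjecture in a sharp form.
\end{abstract}

\section{Introduction}

\subsection{Metrics with the same geodesics}

All objects are $C^\infty$, and $M=M^n$ is a connected manifold without boundary.

\begin{Def}{\rm
Riemannian metrics $g,\bar g$ on $M$ are {\em projectively equivalent} if their unparameterized geodesics coincide. They are {\em strictly non-proportional} at a point if the operator
$$L=\Big(\frac{\det\bar g}{\det g}\Big)^{\frac1{n+1}}\bar g^{-1}g$$
has simple spectrum there.}
\end{Def}

One recovers the second metric as $\bar g=g(L^{-1}\cdot,\cdot)/\det L$. By \cite{Sin,BM03}, projective equivalence amounts to the equation
\begin{equation}\label{eq}
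(\nabla_XL)Y=g(\Lambda,Y)X+g(X,Y)\Lambda,\qquad \Lambda=\tfrac12\grad\tr L .
\end{equation}
We call $(M,g,L)$ a {\em triple} if $L$ is a self-adjoint solution of (\ref{eq}). We do not require $L>0$, so $L$ may be replaced by $\pm L+c\,\Id$. An {\em isomorphism} of triples is an isometry preserving $L$. Away from bifurcations, triples have been known since 1896.

\begin{Th}[Levi-Civita \cite{LC}]\label{LC}
Let $L$ be self-adjoint, with eigenvalues of constant multiplicities. Then (\ref{eq}) holds if and only if $M$ is locally a product of intervals with coordinates $x_1,\dots,x_k$ and of Riemannian manifolds $(N_c,g_c)$, indexed by constants $c$, such that
\begin{equation}\label{model}
\begin{gathered}
g=\sum_{i=1}^k\Big(\prod_{l\ne i}|\mu_i-\mu_l|\Big)dx_i^2+\sum_c|P(c)|\,g_c,\\
L\partial_i=\mu_i\partial_i,\qquad L|_{TN_c}=c\,\Id .
\end{gathered}
\end{equation}
Here $\mu_i=\mu_i(x_i)$ and $P(\tau)=\prod_i(\tau-\mu_i)$. A simple constant eigenvalue may be counted either among the $\mu_i$ or among the $c$.
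\end{Th}

Points of bifurcation on surfaces were described in \cite{Kol,BMF}. The main theorem of Matveev \cite{Mat} describes them in every dimension for metrics that are strictly non-proportional somewhere. This hypothesis bounds all multiplicities by three. Later results on singular points concern mainly indefinite metrics. The paper \cite{BKM} treats $\mathrm{gl}$-regular points, which in the Riemannian case are just the points with simple spectrum, and \cite{AB} treats real-analytic surfaces. For the general question see \cite[Problem 4.2]{Problems}.

We prove two classification theorems, in which nothing is assumed about the eigenvalues. Their exact statements follow the construction of the models.
\begin{itemize}
\item Near every point, a triple is glued from prime triples of four explicit types (Theorem~\ref{local} in Section~\ref{general}).
\item If $g$ is complete, the universal cover of the triple is glued from triples with $L=c\,\Id$ and from explicit triples on $S^d$ and $\R^d$, which we call chains (Theorem~\ref{global} in Section~\ref{chains}).
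\end{itemize}

\subsection{The geodesic rigidity conjecture}

A {\em local product structure} is a Riemannian metric together with two complementary foliations of positive dimensions, which are locally those of a Riemannian product. Conjecture~1 of \cite{Mat} says that a closed manifold with nonproportional projectively equivalent metrics has such a structure or is covered by a sphere. Our global description gives a necessary and sufficient condition.

\begin{Th}\label{closed}
A closed connected manifold $M^n$, $n\ge2$, admits nonproportional projectively equivalent Riemannian metrics if and only if at least one of the following holds:
\begin{enumerate}
\item $M$ admits a local product structure;
\item $M$ is diffeomorphic to $S^n/\Gamma$, where $\Gamma\subset O(n+1)$ is a finite, possibly trivial, group that acts freely on $S^n$ and reducibly on $\R^{n+1}$.
\end{enumerate}
\end{Th}

By de Rham's theorem, this implies the following.

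\begin{Cor}
A closed simply connected manifold of dimension at least two admits such metrics if and only if it is diffeomorphic to the standard sphere or to a product of manifolds of positive dimensions. In particular, exotic spheres and the spaces $\mathbb CP^m$, $\mathbb HP^m$, $m\ge2$, admit none.
\end{Cor}

Matveev proved the conjecture for $n=3$ \cite{three} and for infinite fundamental groups \cite{hyp}; the survey \cite{survey} also discusses $n=2$. I recall that he has announced a statement close to Theorem~\ref{closed} in lectures. I know of no published proof, and I claim no priority for the statement.

We also prove the following result. It is announced without proof in \cite[Theorem 2]{Mat} as a theorem of Topalov and Matveev; a rational homotopy version is in \cite{KM}.

\begin{Cor}\label{spheres}
If projectively equivalent metrics on a closed connected manifold are strictly non-proportional at some point, then the manifold is finitely covered by a product of spheres.
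\end{Cor}

\subsection{Methods and their origin}

We use the integrals of Matveev and Topalov \cite{MT} and the ordering of eigenvalues that they imply \cite{hyp}. We also use the splitting and gluing construction of \cite{Mat,BM11}, with a different normalization. The holomorphic argument in dimension two is Kolokoltsov's \cite{Kol}. For metrics of constant curvature, our models reduce to classical separating coordinates, cf.\ \cite{RM}.

The new local step shows that a bifurcation of any multiplicity forces rotational symmetry. The new global step unfolds all bifurcations at once and produces a complete manifold to which de Rham's theorem applies. Its prototype is the branched covering by a flat torus in the theory of Liouville surfaces and Liouville manifolds \cite{Kol,Kiy}. No result of \cite{Mat} is used without proof.

\section{Local description near bifurcations}

\subsection{Constant and variable eigenvalues}

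Besides Theorem~\ref{LC}, we quote three facts.
\begin{itemize}
\item[(F1)] For every $\tau$, the function $I_\tau(v)=g(\adj(\tau-L)v,v)$ is an integral of the geodesic flow \cite{MT}. Here $\adj$ denotes the adjugate.
\item[(F2)] For $n\ge2$, a solution $L$ of (\ref{eq}) is determined by its 2-jet at one point \cite{Sin,EM}.
\item[(F3)] A smooth function that is even in a variable $\rho$ is a smooth function of $\rho^2$ and the other variables \cite{Wh}.
\end{itemize}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $L$.

\begin{Lemma}[cf.\ \cite{hyp,Mat}]\label{order}
If $x,y$ are joined by a geodesic, then $\lambda_j(x)\le\lambda_{j+1}(y)$. If $\lambda_j=\lambda_{j+1}$ on a nonempty open set, then both are equal to one constant on all of $M$.
\end{Lemma}

\Proof For a unit vector $v$, $I_\tau(v)$ is the characteristic polynomial of the compression of $L$ to $v^\perp$. Its roots therefore satisfy $\lambda_j\le\tau_j(v)\le\lambda_{j+1}$. By (F1) they are constant along geodesics, which gives the first statement.

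Let $\lambda_j=\lambda_{j+1}$ on an open set $V$, and let $B$ be a convex ball meeting $V$. By the first statement, both eigenvalues equal a constant $c$ on $V\cap B$. Hence, for any $y\in B$, we have $\tau_j(v)=c$ on a nonempty open set of directions $v$ at $y$. Let $m\ge0$ be the multiplicity of $c$ at $y$. For generic $v$, the order of $c$ as a root of $I_\tau(v)$ is exactly $\max(m-1,0)$. These roots are the $\tau_i$ with $\lambda_i(y)=\lambda_{i+1}(y)=c$. Thus $\lambda_j=\lambda_{j+1}=c$ on $B$, and by connectedness on $M$. Lemma~\ref{order} is proved.

\begin{Def}{\rm
A {\em marking} of a triple declares some of the functions $\lambda_j$ to be {\em variable}, in such a way that all the others are constant and the variable ones are simple on a dense set.}
\end{Def}

By Lemma~\ref{order}, the nonconstant eigenvalues define a marking. For a marked triple we write $\mu_1\le\dots\le\mu_k$ for the variable eigenvalues, $m_c$ for the number of the remaining ones that equal $c$, and $M_0$ for the open dense set where all $\mu_i$ are simple. Formula (\ref{model}) holds locally on $M_0$. The polynomial
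$$P(\tau)=\prod_i(\tau-\mu_i)=\det(\tau-L)\big/\prod_c(\tau-c)^{m_c}$$
has smooth coefficients on $M$.

\subsection{Splitting and gluing}

Let $(M_\alpha,g_\alpha,L_\alpha)$ be finitely many marked triples whose eigenvalues take values in pairwise disjoint intervals. Their {\em sum} $\bigoplus M_\alpha$ is the product manifold with
\begin{equation}\label{sum}
L=\bigoplus L_\alpha,\qquad g=\sum_\alpha g_\alpha(C_\alpha\cdot,\cdot),\qquad
C_\alpha=\pm\prod_{\beta\ne\alpha}P_\beta(L_\alpha).
\end{equation}
The sign is chosen so that $C_\alpha>0$. The operation is associative.

\begin{Lemma}\label{split}
A sum of marked triples is a marked triple. Conversely, every point $p$ of a marked triple has a neighborhood that is a sum of marked triples whose operators are scalar at $p$.
\end{Lemma}

\Proof If all summands have the form (\ref{model}), so does their sum. Hence (\ref{eq}) holds for (\ref{sum}) on a dense set, and thus everywhere.

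For the converse, group the eigenvalues near $p$ by their values at $p$. Each group defines a smooth distribution $D_\alpha$, an operator $L_\alpha=L|_{D_\alpha}$ and a factor $P_\alpha$ of $P$ with smooth coefficients. Define $g_\alpha$ on $D_\alpha$ by (\ref{sum}), and put $h=\sum g_\alpha$.

On $M_0$, the pair $g_\alpha,L_\alpha$ is given by (\ref{model}) in the variables of its own group. So on $M_0$, and by continuity everywhere near $p$, the $D_\alpha$ are $h$-parallel and $L_\alpha$ is $h$-parallel along $D_\beta$ for $\beta\ne\alpha$. Thus $h$ and $L$ are local products. Each factor satisfies (\ref{eq}) on a dense set, hence everywhere. Lemma~\ref{split} is proved.

\subsection{Prime triples}

Let $f$ be a smooth function near $0\in\R$ with $f(0)=c$ and $f'(0)=1/\kappa>0$. We write $d\theta^2$ for the metric of a unit sphere; it is zero on $S^0=\{\pm1\}$.

\begin{Def}{\rm
The {\em prime triples} are the following, where $d\ge2$ and $\delta>0$ is small.
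\begin{itemize}
\item[(C)] {\em Constant:} any Riemannian manifold, with $L=c\,\Id$ and no variable eigenvalue.
\item[(I)] {\em Interval:} an open interval with $g=dw^2$ and any smooth variable eigenvalue $\mu(w)$.
\item[(R)] {\em Radial:} the set of $w=r\theta\in\R^d$, where $0\le r<\delta$ and $\theta\in S^{d-1}$, with
$$\mu=f(\pm r^2),\qquad g=dr^2+\kappa|\mu-c|\,d\theta^2,\qquad L\partial_r=\mu\partial_r .$$
\item[(P)] {\em Parabolic:} the set of $(u,w)=(s^2-t^2,\,2st\theta)\in\R\times\R^{d-1}$, where $0\le s,t<\delta$ and $\theta\in S^{d-2}$, with
\begin{gather*}
\mu_+=f(s^2),\quad\mu_-=f(-t^2),\qquad L\partial_s=\mu_+\partial_s,\quad L\partial_t=\mu_-\partial_t,\\
g=(\mu_+-\mu_-)(ds^2+dt^2)+\kappa(\mu_+-c)(c-\mu_-)\,d\theta^2 .
\end{gather*}
\end{itemize}
In (R) and (P), $L=c\,\Id$ along the spheres, and the variable eigenvalues are $\mu$ and $\mu_\pm$ respectively.}
\end{Def}

The singular models of \cite{Mat} correspond to (R) with $d=2$ and (P) with $d=2,3$.

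\begin{Lemma}\label{smooth}
The formulas (R) and (P) define smooth triples in the coordinates $w$ and $(u,w)$.
\end{Lemma}

\Proof They have the form (\ref{model}) on a dense set, so we need only check smoothness and positivity. Write $f(x)=c+xq(x)$, so that $\kappa q(0)=1$. In case (R), with $q=q(\pm|w|^2)$,
$$g=\kappa q\,|dw|^2+\frac{1-\kappa q}{|w|^2}(w\cdot dw)^2,\qquad L=c\,\Id\pm q\,ww^T.$$
Both tensors are smooth, and $g$ is Euclidean at the origin.

In case (P) put $\sigma_+=s^2$ and $\sigma_-=-t^2$. Then $\sigma_++\sigma_-=u$ and $(\sigma_+-\sigma_-)^2=u^2+|w|^2$. By (F3), smooth symmetric functions of $\sigma_\pm$ are smooth in $(u,w)$. Two such functions are
$$A=\frac{f(\sigma_+)-f(\sigma_-)}{\sigma_+-\sigma_-},\qquad B=\kappa\,q(\sigma_+)q(\sigma_-).$$
They agree when $\sigma_+\sigma_-=0$, so $A-B=\sigma_+\sigma_-E$ with $E$ smooth and symmetric. Since $\sigma_+\sigma_-=-|w|^2/4$, we obtain
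$$4g=A\,du^2+B\,|dw|^2-\tfrac14E\,(w\cdot dw)^2 .$$
This is smooth, and equals $f'(0)(du^2+|dw|^2)$ at the origin.

The operator $L_0=\left(\begin{smallmatrix}u&w^T/2\\ w/2&0\end{smallmatrix}\right)$ has the eigenvalues $\sigma_+,\sigma_-,0$ on $\partial_s$, $\partial_t$ and the spheres. Let $F_1+F_2x$ interpolate $q(x)$ at $\sigma_\pm$. Then $F_1,F_2$ are smooth and symmetric, and $L=c\,\Id+F_1L_0+F_2L_0^2$. Lemma~\ref{smooth} is proved.

\subsection{Points where $L$ is scalar}

\begin{Lemma}\label{scalar}
If $L(p)=c\,\Id$ in a triple of dimension $d\ge2$, then a neighborhood of $p$ is of type (C), or of type (R) or (P) with $p$ as the origin.
\end{Lemma}

\Proof We may assume $c=0$. Write $X\odot Y$ for the operator $g(X,\cdot)Y+g(Y,\cdot)X$, so that $\nabla_XL=X\odot\Lambda$. Put $H=\nabla\Lambda$; it is self-adjoint. We have
\begin{equation}\label{H}
HL=LH,\qquad H(p)=b\,\Id\quad\text{for some }b\in\R .
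\end{equation}
Indeed, $4L\Lambda=\grad\tr L^2$, so the operator
$$X\mapsto\nabla_X(L\Lambda)=|\Lambda|^2X+g(X,\Lambda)\Lambda+LHX$$
is self-adjoint. This is the first identity. Since $L(p)=0$, the Ricci identity gives $Y\odot HX=X\odot HY$ at $p$. Taking orthogonal eigenvectors $X,Y$ of $H(p)$ gives the second.

Consider the geodesic $\exp(rv)$, $|v|=1$. In a parallel frame along it,
\begin{equation}\label{ray}
L=v\odot z,\qquad z(0)=0,\quad z'=\Lambda,\quad z''=Hv .
\end{equation}
Hence the eigenvalues of $L$ are $\mu_\pm=g(v,z)\pm|z|$ and $d-2$ zeros. Put $a=\Lambda(p)$. All estimates below are uniform in $v$.

\medskip\noindent{\em Case 1: $a=0$, $b=0$.} The 2-jet of $L$ vanishes at $p$, so $L=0$ by (F2).

\medskip\noindent{\em Case 2: $a=0$, $b\neq0$.} Changing the sign of $L$ changes the sign in (R), so let $b>0$. Then $L=br^2g(v,\cdot)v+O(r^3)$. On a punctured ball $\mu_+$ is simple, with a unit eigenvector $e=\partial_r+O(r)$, and
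$$e(\mu_+)=g((\nabla_eL)e,e)=2g(\Lambda,e)=e(\tr L).$$
Thus $\mu_-=\tr L-\mu_+$ is constant on the integral curves of $e$. These curves tend to $p$ in backward time, so $\mu_-=0$. This means that $z$ is proportional to $v$. The eigenspaces of $L$ are therefore the radial lines and the tangent spaces of the distance spheres.

By Theorem~\ref{LC}, $\mu_+=\mu_+(r)$ and $g=dr^2+\mu_+g_0$, where $g_0$ does not depend on $r$. Letting $r\to0$ gives $g_0=d\theta^2/b$. The function $\tr L(\exp rv)=\mu_+(|r|)$ is smooth and even, so it equals $f(r^2)$ with $f'(0)=b$. This is (R).

\medskip\noindent{\em Case 3: $a\ne0$, $d=2$.} Here $\mu_+-\mu_-=2|a|r+O(r^2)$. Take an isothermal complex coordinate $\omega$ centered at $p$, and write the trace-free part of $Lg^{-1}$ as $2\,\mathrm{Re}(A\partial_\omega^2)$. Off $p$, Theorem~\ref{LC} gives local coordinates with $g=(\mu_+(s)-\mu_-(t))(ds^2+dt^2)$, and we may take $\xi=s+it$ holomorphic. In these coordinates the trace-free part is $\frac12(\partial_s^2-\partial_t^2)=2\,\mathrm{Re}\,\partial_\xi^2$.

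So $A=(d\omega/d\xi)^2$ is holomorphic off $p$. Since $|A|$ is comparable to $\mu_+-\mu_-$, it is holomorphic at $p$ and has a simple zero there. Consequently
$$u+iw=(s+it)^2:=\Big(\int_0^\omega\frac{d\omega}{\sqrt A}\Big)^2$$
is a holomorphic coordinate near $p$. On a small square in the $(s,t)$-plane, $\mu_+$ depends only on $s$ and $\mu_-$ only on $t$, and both vanish at the origin. Put $f(u)=\tr L(u,0)$. Then $\mu_+=f(s^2)$, $\mu_-=f(-t^2)$ and $f'(0)>0$. This is (P).

At $p$ we have $g=\frac14f'(0)(du^2+dw^2)$ and $d\tr L=f'(0)\,du$. Hence
\begin{equation}\label{norm}
|a|^2=f'(0).
\end{equation}

\noindent{\em Case 4: $a\ne0$, $d\ge3$.} Let $\perp$ denote the component orthogonal to $v$, so that $\mu_+\mu_-=-|z^\perp|^2$. We first show that, in a small ball, $z^\perp$ vanishes exactly on the {\em axis} $\exp(\R a)$.

For directions with $|g(v,a)|\le|a|/2$, this follows from $z=ra+O(r^2)$. For the other directions, $|g(v,z)|\ge r|a|/4$. By (\ref{H}), the operator $H_0=H-b\,\Id$ is $O(r)$ and commutes with $L$. The orthogonal component of $H_0Lv=LH_0v$ reads
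$$2g(v,z)\,(z^\perp)''+(H_0z^\perp)^\perp=g(v,H_0v)\,z^\perp .$$
Hence $|(z^\perp)''|\le C|z^\perp|$. Gronwall's inequality gives $|z^\perp-ra^\perp|\le C'r^3|a^\perp|$, which proves the claim.

Off the axis we thus have $\mu_-<0<\mu_+$. By Theorem~\ref{LC}, $g$ is there locally a warped product $g_D+|\mu_+\mu_-|g_0$. Its base is tangent to $D=\mathrm{im}\,L=\mathrm{span}(v,z)$, so the leaves of $D$ are totally geodesic. Since $v\in D$, the plane $D$ is parallel along each radial geodesic off the axis, and the self-adjoint curvature operator $R(\cdot,v)v$ preserves $D$ and $D^\perp$. The limit of $D$ at $r=0$ is $\mathrm{span}(v,a)$. So a Jacobi field vanishing at $p$, with initial derivative in this plane or orthogonal to it, stays in $D$ or in $D^\perp$ respectively.

Write normal coordinates as $x\,a/|a|+\rho\theta$, with $\theta\in S^{d-2}\subset a^\perp$. We have just shown that $D$ is tangent to the half-planes $\theta=\mathrm{const}$, and that $D^\perp$ is tangent to the spheres $(x,\rho)=\mathrm{const}$. Both are connected. Hence $g_D$ and $L|_D$ do not depend on $\theta$, and $g_0$ does not depend on $(x,\rho)$. For $x=0$ and $\rho\to0$ we have $|\mu_+\mu_-|\sim|a|^2\rho^2$, whence $g_0=d\theta^2/|a|^2$.

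Fix $\theta$ and let $\rho$ take both signs. The resulting surface is a triple, since it has the form (\ref{model}) off the axis. Case 3 gives coordinates $(u,w)$ on it in which the axis is $w=0$. The maps $\rho\mapsto-\rho$ and $w\mapsto-w$ are nontrivial isometries fixing the axis pointwise, so they coincide. By (F3), $u=U(x,\rho^2)$ and $w=\rho W(x,\rho^2)$, where $U_xW\ne0$ at the origin. Thus $(U,\,W\rho\theta)$ is a smooth coordinate system on $M$ near $p$. By (\ref{norm}), the triple has the form (P) in it. Lemma~\ref{scalar} is proved.

\subsection{General case}\label{general}

\begin{Th}\label{local}
Every point $p$ of every triple has a neighborhood isomorphic to a sum of prime triples, and every such sum is a triple. In particular, two Riemannian metrics are projectively equivalent if and only if $(g,L)$ is such a sum near every point.

If the triple is marked, and no variable eigenvalue that is multiple at $p$ is constant near $p$, then the isomorphism can be chosen to respect the marking.
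\end{Th}

\Proof If no marking is given, shrink $M$ so that the eigenvalues that are constant near $p$ are constant, and declare the others variable. Apply Lemma~\ref{split}. One-dimensional summands are of type (I) or (C). The others are described by Lemma~\ref{scalar}. In these, the variable eigenvalues are exactly those that are nonconstant near $p$, as in the models. The converse follows from Lemmas~\ref{split} and~\ref{smooth}. Theorem~\ref{local} is proved.

\section{Global description}

\subsection{Chains}\label{chains}

Let $J_1,\dots,J_k\subset\R$, $k\ge1$, be intervals with nonempty interior, and let $\mu_i:J_i\to\R$ be smooth. An endpoint of $J_i$ that belongs to $J_i$ is a {\em wall}, and the value of $\mu_i$ at a wall is a {\em node}. Assign to each node $c$ an integer $m_c\ge0$ and a number $\kappa_c>0$. We require the following.
\begin{itemize}
\item[(i)] For $i<k$, both $\max\mu_i$ and $\min\mu_{i+1}$ are attained, and they equal the same node $c_i$.
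\item[(ii)] No $\mu_i$ equals a node at an interior point of $J_i$. For nodes other than $c_1,\dots,c_{k-1}$, we have $m_c\ge1$.
\item[(iii)] Near a wall $a\in J_i$ with value $c$, we have $\mu_i(x)=f_a(\pm(x-a)^2)$, where $f_a$ is smooth and $f_a'(0)=1/\kappa_c$. If walls $a\in J_i$ and $b\in J_{i+1}$ have the same value, then $f_a$ and $f_b$ have the same Taylor series at $0$.
\end{itemize}
By (ii), the only possible further nodes are $c_0=\inf\mu_1$ and $c_k=\sup\mu_k$.

\begin{Def}{\rm
The {\em chain} with these data is the space
$$N=\Big(\prod_iJ_i\times\prod_{\text{nodes }c}S^{m_c}\Big)\Big/\sim,$$
where $S^{m_c}$ is collapsed to a point wherever $P(c)=0$. It carries the tensors (\ref{model}) with $g_c=\kappa_c\,d\theta_c^2$.}
\end{Def}

A chain without nodes is a triple of type (I). In general, we define a chart near a point of $N$ as follows. For each node $c$, at most two coordinates $x_i$ of the point lie at walls with value $c$.
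\begin{itemize}
\item If $x_i=a$ is the only one, replace $(x_i,\theta_c)$ by $w=|x_i-a|\,\theta_c$.
\item If $x_i=a$ and $x_{i+1}=b$ are two such, replace $(x_i,x_{i+1},\theta_c)$ by $(u,w)=(s^2-t^2,2st\theta_c)$, where $t=|x_i-a|$ and $s=|x_{i+1}-b|$.
\end{itemize}
Keep all other $x_i$ and $\theta_c$. By (iii), in this chart (\ref{model}) is a sum of prime triples.

\begin{Lemma}\label{chain}
A chain $N^n$ with at least one node is a smooth triple, and $n\ge2$. There is a diffeomorphism $y=(y_0,\dots,y_k)$ of $N$ onto the unit sphere
$$S^n\subset\R^{m_0+1}\oplus\dots\oplus\R^{m_k+1},$$
or onto its part given by $y_0>0$, by $y_k>0$, or by both inequalities. Here $m_j=m_{c_j}$ if $c_j$ is a node, and $m_j=0$ otherwise. This diffeomorphism turns all automorphisms of $N$ into elements of $\prod_jO(m_j+1)$.
\end{Lemma}

\Proof The inequality $n\ge2$ follows from (ii). We choose auxiliary functions $\nu_i:J_i\to[i-1,i]$ such that $\nu_i=j\pm(x-a)^2$ near each wall $a$ with value $c_j$.

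If $c_{i-1}$ and $c_i$ are both nodes, they are the values at the two walls of $J_i$. We then let $\nu_i$ be a smooth bijection with nonzero derivative in the interior.

If $c_0$ is not a node, $J_1$ has two walls or one, with value $c_1$. Accordingly, let $\chi$ be a smooth bijection of $J_1$ onto $[-1,1]$, odd about the midpoint, or onto $(0,1]$. We take $\chi'\ne0$ in the interior, and put $\nu_1=\chi^2$ and $\theta_{c_0}=\mathrm{sign}\,\chi$. If $c_k$ is not a node, we proceed in the same way with $\nu_k=k-\chi^2$.

Now use sphero-conical coordinates:
$$Q(\tau)=\prod_i(\tau-\nu_i),\qquad y_j=\sqrt{\frac{|Q(j)|}{j!\,(k-j)!}}\;\theta_{c_j}.$$
Then $Q(\tau)/\prod_{j=0}^k(\tau-j)=\sum_j|y_j|^2/(\tau-j)$. This identity defines a bijection between $\prod_i[i-1,i]$ and the simplex of the numbers $|y_j|^2$ with sum $1$. So $y$ is a bijection onto the stated set.

In a chart, $Q$ is a product of pairwise coprime factors of the forms
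$$\tau-\nu_i(x_i),\qquad \tau-j\mp|w|^2,\qquad(\tau-j)^2-u(\tau-j)-\tfrac14|w|^2 .$$
Each $y_j$ equals one of $w$, $\theta_{c_j}$, $\chi$, multiplied by a positive smooth function of the coefficients of these factors. Hence $y$ is smooth in the chart. Conversely, $Q$ depends polynomially on $y$, and coprime monic factors depend smoothly on their product. So all coordinates of the chart are smooth functions of $y$. It follows that the charts are compatible and that $y$ is a diffeomorphism.

An automorphism preserves the open set $\prod\mathrm{int}\,J_i\times\prod S^{m_c}$, where no $P(c)$ vanishes. There it preserves the eigendistributions and the forms $dx_i^2$, $d\theta_c^2$. On one component it is therefore a product of isometries of the spheres and of isometries of the $J_i$ preserving $\mu_i$ and the set of walls. This product is an automorphism of all of $N$, and so it equals the given isometry. Such an isometry of $J_i$ is the identity unless it exchanges two walls with the same value. In that case it changes the sign of $\chi$, that is, of $y_0$ or $y_k$. Lemma~\ref{chain} is proved.

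\medskip
Thus every chain is diffeomorphic to $\R^n$, or to $S^n$ with $n\ge2$. In particular, it is simply connected.

\begin{Th}\label{global}
Let $(M,g,L)$ be a triple with complete $g$. Then its universal cover is isomorphic to a sum of chains and of complete simply connected triples of type (C).
\end{Th}

\begin{Rem}{\rm
Conversely, every such sum is a triple. It is complete if its chains are compact, since $g$ is then bi-Lipschitz to the product metric. A sum with noncompact chains may be incomplete, and we give no criterion for this.}
\end{Rem}

In Sections~\ref{unfold}--\ref{develop}, $g$ is complete, and the variable eigenvalues are those that are nonconstant on $M$.

\subsection{Unfolding the bifurcations}\label{unfold}

\begin{Lemma}\label{tight}
If $\lambda_j$ is multiple at $p$ and constant near $p$, then it is constant on $M$.
\end{Lemma}

\Proof Let $c=\lambda_j(p)$. If another eigenvalue also equals $c$ near $p$, apply Lemma~\ref{order}. Suppose there is none.

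Near $p$, the operator $(-1)^{n-j}\adj(c-L)$ is positive semidefinite, and it vanishes at $p$. So every $v\in T_pM$ is a critical point of $I_c:TM\to\R$. By (F1), the critical set is invariant under the geodesic flow. The fiber derivative of $I_c$ gives $\adj(c-L)\dot\gamma=0$ along every geodesic $\gamma$ from $p$. By completeness, $c$ is an eigenvalue at every point.

Near any point $q$, some $\lambda_i$ is then identically $c$. This is clear if $c$ is simple at $q$, and otherwise it follows from the list of prime triples. So the interiors of the sets $\{\lambda_i=c\}$ cover $M$. By Lemma~\ref{order} and our assumption, they are disjoint. Hence $\lambda_j=c$ on $M$. Lemma~\ref{tight} is proved.

\medskip
By Theorem~\ref{local}, each point is now the center of a {\em standard neighborhood} $U$, that is, of a sum of prime triples with the marking of $M$. We take its constant summands to be small balls and its intervals to be $(-\delta,\delta)$. Define $\pi_U:\hat U\to U$ as the product of the identity maps of the constant summands and the following maps:
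$$\begin{array}{lll}
\text{(I), (R):}&(-\delta,\delta)\times S^{d-1},&(r,\theta)\mapsto r\theta,\\
\text{(P):}&(-\delta,\delta)^2\times S^{d-2},&(s,t,\theta)\mapsto(s^2-t^2,2st\theta).
\end{array}$$
Here $d=1$ for (I). The map $\pi_U$ is proper, and it maps each component of $\hat U$ onto $U$.

Each $\mu_i$ is a smooth function of one of the coordinates $r,s,t$; let $\partial_i$ be the corresponding coordinate field. The pull-back of $g$ is given by (\ref{model}). Over $U\cap M_0$, the map $\pi_U$ is a covering with $2^k$ sheets. The vectors $d\pi_U(\partial_i)$ identify these sheets with the $2^k$ ways to orient the eigenlines of $\mu_1,\dots,\mu_k$.

\begin{Lemma}\label{product}
There are open intervals $I_i$, complete simply connected manifolds $(X_c,g_c)$ of dimensions $m_c$, and a smooth surjection
$$\Psi:X=\prod_iI_i\times\prod_cX_c\to M$$
with the following properties.
\begin{enumerate}
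\item The function $\mu_i\circ\Psi$ is a smooth function $\mu_i(x_i)$ of $x_i\in I_i$, and $\Psi^*g$ is given by (\ref{model}).
\item For a standard $U$, each component $W$ of $\Psi^{-1}(U)$ covers a component of $\hat U$. The covering respects the maps to $U$, the fields $\partial_i$, the factor foliations and the metrics $g_c$.
\item If $\Psi(\xi)=\Psi(\xi')\in M_0$, there is a map $\gamma:X\to X$ with $\gamma\xi=\xi'$ and $\Psi\gamma=\Psi$. It is a product of isometries $\gamma_i$ of $I_i$ preserving $\mu_i$ and isometries $\gamma_c$ of $X_c$.
\end{enumerate}
\end{Lemma}

\Proof We first glue the manifolds $\hat U$. Take $q\in M_0$ and orient the eigenlines of the $\mu_i$ at $q$. This determines the commuting fields $\partial_i$ of (\ref{model}) near $q$. Their joint flow is a germ $(\R^k,0)\to(M,q)$. Let $\hat M$ be the closure of the set of 2-jets of all these germs in the jet bundle $J^2_0(\R^k,M)$.

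Assign to $\xi\in\hat U$ the 2-jet of $x\mapsto\pi_U(\xi+\sum x_i\partial_i)$. The point $\xi$ is recovered smoothly from this jet. For (I) and (R) we have $\theta=\partial_rw$ and $r=w\cdot\theta$, and for (P) we have
$$s=\tfrac12\partial_su,\qquad t=-\tfrac12\partial_tu,\qquad\theta=\tfrac12\partial_s\partial_tw .$$
Since $\pi_U$ is proper, we obtain a closed embedding of $\hat U$ in the jet bundle over $U$. Since $\pi_U^{-1}(M_0)$ is dense in $\hat U$, the image is the part of $\hat M$ over $U$.

Thus $\hat M$ is a smooth manifold with a proper map $\pi$ to $M$. The group $\{\pm1\}^k$ acts on it by sign changes in $\R^k$, transitively on each fiber over $M_0$.

The fields $\partial_i$, the functions $\mu_i$, the eigendistributions $K_c$ of the constant eigenvalues and the metric $h=\sum dx_i^2+\sum g_c$ are defined intrinsically on $\pi^{-1}(M_0)$. They extend smoothly to each $\hat U$, where $h$ is a Riemannian product metric. Hence they extend to $\hat M$. Put
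$$h'=h+\sum_id\mu_i^2 .$$
This is still a local product metric, for which the $\R\partial_i$ and the $K_c$ are parallel.

The metric $h'$ is complete. Indeed, along a curve of finite $h'$-length all $\mu_i$ are bounded. By (\ref{model}), the projection of the curve has finite $g$-length, and so lies in a compact set. Since $\pi$ is proper, the curve itself lies in a compact set.

Let $X$ be the universal cover of a component of $\hat M$, and let $\Psi$ be its map to $M$. By de Rham's theorem, $X$ is the product of the leaves of the parallel distributions. Parameterizing the one-dimensional factors by the flows of the $\partial_i$ gives the intervals $I_i$. If the image of $\Psi$ meets a standard neighborhood, it contains that neighborhood; so $\Psi$ is onto.

Properties 1 and 2 hold by construction. In property 3, the images of $\xi,\xi'$ in $\hat M$ differ by a sign change, which therefore preserves our component. Its lift taking $\xi$ to $\xi'$ preserves $h$, the $\mu_i$ and each foliation, so it has the stated form. Lemma~\ref{product} is proved.

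\subsection{Reflections and the data of the chains}

Call $c$ a {\em collision value} if, at some point of $M$, a variable eigenvalue equals $c$ and is multiple. Such a $c$ is a constant eigenvalue, or $c=\max\mu_i=\min\mu_{i+1}$ for some $i$ by Lemma~\ref{order}. So there are finitely many collision values. Call $a\in I_i$ a {\em mirror} if $\mu_i(a)$ is a collision value.

\begin{Lemma}\label{mirror}
Let $a\in I_i$ be a mirror with value $c$.
\begin{enumerate}
\item Near $a$ we have $\mu_i=f_a(\pm(x-a)^2)$ with $f_a'(0)>0$. If $b\in I_{i+1}$ is a mirror with the same value, then $f_a$ and $f_b$ have the same Taylor series at $0$.
\item The reflection in $a$ preserves $I_i$ and $\mu_i$.
\item The number $\kappa_c=1/f_a'(0)$ depends only on $c$. If $m_c\ge1$, then $(X_c,g_c)$ is the universal cover of $(S^{m_c},\kappa_c\,d\theta^2)$.
\end{enumerate}
\end{Lemma}

\Proof There is a point $\xi\in X$ with $x_i=a$ at which $\mu_i$ is multiple. If $m_c\ge1$, any point with $x_i=a$ will do. Otherwise another $\mu_l$ attains $c$, and we choose $x_l$ accordingly. Take a standard neighborhood $U$ centered at $\Psi(\xi)$, and let $W$ be the component of $\xi$ in $\Psi^{-1}(U)$. Then $\mu_i$ belongs to a summand (R) or (P), and on $W$ the function $x_i-a$ is its coordinate $r$, $s$ or $t$. This proves statement 1; for its second part, choose $x_{i+1}(\xi)=b$.

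The involution $(r,\theta)\mapsto(-r,-\theta)$, respectively $(s,t,\theta)\mapsto(-s,-t,\theta)$, preserves $\pi_U$ and each component of $\hat U$, and it reverses $\partial_i$. Take two points over $M_0$ exchanged by it, lift them to $W$, and apply Lemma~\ref{product}(3). The isometry $\gamma_i$ reverses orientation and takes some point $a+\epsilon$ to $a-\epsilon$. It is the reflection in $a$, which proves statement 2.

If $m_c=0$, two adjacent intervals contain mirrors with value $c$, so statement 3 follows from statement 1. If $m_c\ge1$, the leaves of $K_c$ in $\hat U$ are spheres with metric $d\theta^2/f_a'(0)$, and $X_c$ covers them. For $m_c\ge2$, the curvature of $X_c$ determines $f_a'(0)$.

For $m_c=1$ these leaves are circles of length $\ell=2\pi/\sqrt{f_a'(0)}$. Consider the deck transformation of $X$ over $\hat M$ given by one such circle. Near $\xi$, and hence everywhere, it translates $X_c=\R$ by $\ell$ and fixes the other coordinates. So $\ell$ is an integer multiple of the corresponding length at any other mirror with value $c$. By symmetry the two lengths are equal. Lemma~\ref{mirror} is proved.

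\medskip
The mirrors form a closed discrete subset of $I_i$, invariant under the reflections in its points. Let $J_i$ be the closure in $I_i$ of a component of its complement. Then $J_i$ is the quotient of $I_i$ by the group generated by these reflections. We write $x\mapsto\bar x$ for the quotient map; it preserves $\mu_i$.

Divide the indices $1,\dots,k$ into maximal runs in which the ranges of consecutive $\mu_i$ meet. Since $X$ is a product, a common value of two ranges is a collision value. A collision value lying in only one range has $m_c\ge1$. By Lemmas~\ref{order} and~\ref{mirror}, the data $J_i,\mu_i,m_c,\kappa_c$ of each run satisfy (i)--(iii). They define a chain, and the nodes of these chains are exactly the collision values.

A constant eigenvalue $c$ that is not a node lies outside all the ranges. It gives the triple $(X_c,g_c,c\,\Id)$. The eigenvalues of these triples and of the chains fill pairwise disjoint intervals. Let $N$ be their sum. It is simply connected, and its tensors are given by (\ref{model}).

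\subsection{Proof of Theorem~\ref{global}}\label{develop}

We construct a map $\Phi:X\to N$ and compare it with $\Psi$. For a node $c$, let $\theta_c:X_c\to S^{m_c}$ be the covering from Lemma~\ref{mirror}; for $m_c=0$ put $\theta_c=1$. Let $\varepsilon_c(x)=(-1)^e$, where $e$ is the number of mirrors with value $c$ separating $x_i$ from the interior of $J_i$, summed over $i$.

The point $\Phi(\xi)$ has the coordinates $\bar x_i\in J_i$, the coordinates $\varepsilon_c\theta_c\in S^{m_c}$ for the nodes, and the same coordinates as $\xi$ in the remaining factors $X_c$. At a mirror with value $c$ the sign $\varepsilon_c$ does not matter, because $S^{m_c}$ is collapsed there.

\medskip\noindent{\em Step 1: charts.} Let $\xi\in X$, let $U$ be a small standard neighborhood centered at $\Psi(\xi)$, and let $W$ be the component of $\xi$ in $\Psi^{-1}(U)$. We claim that $\Phi=\varphi\Psi$ on $W$, where $\varphi$ is an isomorphism of $U$ onto an open subset of $N$.

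By Lemma~\ref{product}(2), the universal cover of a component of $\hat U$ is mapped onto $W$ by a product of local isometries of the factors. So the functions $x_i-x_i(\xi)$ are the coordinates $r,s,t$. In a summand (R) or (P), we have $\theta_c=A\theta$ with a constant orthogonal $A$. For small $U$, the only mirrors met on $W$ are among the $x_i(\xi)$. We now compute $\Phi$ in the chart of $N$ at $\Phi(\xi)$.
\begin{itemize}
\item For a summand (P), $\varepsilon_c=\pm\mathrm{sign}(st)$. So $\Phi$ is given by $(s^2-t^2,\,2|st|\varepsilon_c\theta_c)=(u,\pm Aw)$.
\item For a summand (R), $\varepsilon_c=\pm\mathrm{sign}\,r$. So $\Phi$ is given by $|r|\varepsilon_c\theta_c=\pm Aw$. The same holds, with $m_c=0$, for a summand (I) centered at a mirror.
\item The other summands (I), and the summands (C), are mapped isometrically to open subsets of $J_i$, $S^{m_c}$ or $X_c$.
\end{itemize}
Thus $\varphi$ exists and is an open embedding. It is an isomorphism because, over $M_0$, both $\Phi$ and $\Psi$ pull the tensors back to (\ref{model}).

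\medskip\noindent{\em Step 2: transition maps.} Let $\gamma$ be as in Lemma~\ref{product}(3). Each $\gamma_i$ permutes the mirrors and preserves their values. So it induces an isometry of $J_i$ preserving $\mu_i$, and $\varepsilon_c\circ\gamma=\pm\varepsilon_c$ off the mirrors, with a constant sign. For a node $c$ with $m_c\ge1$, the isometry $\gamma_c$ descends to $S^{m_c}$. Hence $\Phi\gamma=\bar\gamma\Phi$ for an automorphism $\bar\gamma$ of $N$.

Let $\varphi,\varphi'$ be two charts from Step 1, and let $q\in U\cap U'\cap M_0$. Choose $\eta\in W$ and $\eta'\in W'$ over $q$, and $\gamma$ with $\gamma\eta=\eta'$. Near $\eta$,
$$\varphi'\Psi=\varphi'\Psi\gamma=\Phi\gamma=\bar\gamma\Phi=\bar\gamma\varphi\Psi .$$
So $\varphi'=\bar\gamma\varphi$ near $q$. Since these maps are local isometries, the equality holds on the whole component of $q$ in $U\cap U'$. Every component meets $M_0$.

\medskip\noindent{\em Step 3: development.} We have an atlas of $M$ with values in $N$, whose transition maps are locally restrictions of automorphisms of $N$. Continuing one chart along paths gives a local isomorphism $\tilde M\to N$ of the universal cover. A local isometry from a complete manifold to a connected one is a covering. Since $N$ is simply connected, this map is an isomorphism. Theorem~\ref{global} is proved.

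\subsection{Closed manifolds and realization}

Let $M$ be closed, and write $\tilde M=\bigoplus N_\alpha$ as in Theorem~\ref{global}. The group $\Gamma=\pi_1(M)$ acts by automorphisms. The summands have disjoint spectra, so $\Gamma$ preserves each factor foliation. By (\ref{sum}), it preserves each $g_\alpha$. Thus it acts by products of automorphisms of the $N_\alpha$, and cocompactly on each of them.

Every summand that is a chain with nodes is a sphere. Otherwise, by Lemma~\ref{chain}, $y_0$ or $y_k$ would be a positive invariant function with infimum zero.

\medskip\noindent{\bf Proof of Theorem~\ref{closed}:} Suppose that $M$ carries a nonproportional pair. If there are at least two summands, the product metric $\sum g_\alpha$ descends to a local product structure on $M$. If there is only one, it is not of type (C), since the metrics are nonproportional. It is therefore a chain, and it has nodes because $n\ge2$. By Lemma~\ref{chain}, $M$ is diffeomorphic to $S^n/\Gamma$ with $\Gamma\subset\prod_{j=0}^kO(m_j+1)$ and $k\ge1$. This group is reducible.

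Conversely, a local product structure $h_1+h_2$ gives the nonproportional metric $h_1+2h_2$ with the same geodesics. If $\Gamma$ preserves a proper nonzero subspace $V\subset\R^{n+1}$, we use Beltrami's construction \cite{Bel}. Let $A=\Id$ on $V$ and $A=2\,\Id$ on $V^\perp$. The map $v\mapsto Av/|Av|$ of $S^n$ commutes with $\Gamma$, preserves great circles, and is not a homothety. The round metric and its pull-back descend to the required pair on $S^n/\Gamma$. Theorem~\ref{closed} is proved.

\medskip\noindent{\bf Proof of Corollary~\ref{spheres}:} Strict non-proportionality gives $m_c\le1$ for all $c$. So each summand is one-dimensional or a chain with nodes. A one-dimensional summand is a Euclidean line, since its isometry group acts cocompactly. Thus $\tilde M=\R^l\times S$, where $S$ is a product of spheres. Moreover, $\Gamma$ is a discrete subgroup of $\mathrm{Isom}(\R)^l\times K$, where $K$ is a product of groups $O(1)$ and $O(2)$.

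The identity component of $K$ is a torus $T$. The group $\Gamma\cap(\R^l\times T)$ is finitely generated, abelian, and of finite index in $\Gamma$. A torsion-free subgroup $\Gamma'$ of finite index in it meets $T$ trivially and projects onto a lattice in $\R^l$. So $\Gamma'$ is the graph of a homomorphism from this lattice to $T$, which extends to a homomorphism $\rho:\R^l\to T$. The map $(x,y)\mapsto(x,\rho(x)^{-1}y)$ induces a diffeomorphism $\tilde M/\Gamma'\to(S^1)^l\times S$. Corollary~\ref{spheres} is proved.

\end{document}
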